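# Non-uniqueness for the semigeostrophic equations in a convex domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the semigeostrophic equations a density is advected by a velocity built from its own optimal transport map. Lipschitz stability of that map gives uniqueness for non-degenerate Hölder densities. Uniqueness of weak solutions has been open since Benamou and Brenier constructed them in 1998. We show that it fails, without forcing, in a bounded convex domain of $\mathbb R^3$. The initial density can be compactly supported and lie in every $L^p$, $p<\infty$. Alternatively, it can be bounded and have finite moments of all orders.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be bounded, open and convex, and let $\rho$ be a measure of mass $|\Omega|$ with finite second moment. By Brenier's theorem [Br] there is a convex function $\phi$ on $\Omega$, unique up to a constant, with $(\nabla\phi)_\#(1_\Omega\,dx)=\rho$. Put $\psi(y)=\sup_{x\in\Omega}(x\cdot y-\phi(x))$. If $\rho$ is a density, $\nabla\psi$ is the inverse optimal map. The semigeostrophic equations in dual variables are

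$$\partial_t\rho_t+\operatorname{div}\big(\rho_t\,J(y-\nabla\psi_t)\big)=0,\qquad J(y_1,y_2,y_3)=(-y_2,y_1,0).\tag{SG}$$

A *weak solution* is a weakly continuous curve of such densities that satisfies (SG) in distributions.

### Previous results

Our starting point is the theorem of Caja-Lopez, Delgadino and Kitagawa [CDK] that optimal maps are Lipschitz in $L^2$ with respect to $W_2$ when the densities are Hölder continuous and bounded below (see also [BM]). Their method goes back to Loeper [L1, L2], who proved a periodic estimate of this kind in order to obtain uniqueness for (SG) by Grönwall's lemma.

Without regularity, the maps are only $\frac13$-Hölder in $W_2$, and this is sharp [O], although the potentials remain Lipschitz [O, LM]. These static results leave open whether the evolution is determined by its data. The following was known.

- **Existence.** Benamou and Brenier [BB] constructed global weak solutions for compactly supported data in $L^p$, $p>3$. Loeper [L2] extended this to measures. For non-degenerate densities there are Eulerian solutions [ACDF] and, on the torus, Hölder bounds for $\partial_t\psi$ [CGLWZ].
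- **Uniqueness.** It holds among positive Hölder continuous periodic solutions [L2], in the weak–strong sense under uniform convexity [FT], and among discrete solutions with well-prepared data [BEPW].

Uniqueness of weak solutions is stated as an open problem in [L1, §9], [L2, §4] and [BEPW, §1]. We know of no earlier counterexample, even among measures.

### The result

**Theorem 1.** *There is a bounded open convex set $\Omega\subset\mathbb R^3$ with the following property. Consider either of the classes*

*(A) compactly supported densities that belong to $L^p$ for every $p<\infty$;*

*(B) bounded densities with finite moments of all orders.*

*The class contains a stationary weak solution $\bar\rho$ of (SG) such that:*

1. *There is a global weak solution $\rho_t$ with $\rho_0=\bar\rho$ that is not constant on any interval $[0,T]$. It stays in the class, with bounds locally uniform in time. Hence $\rho_{(t-\tau)_+}$, $\tau\ge0$, is a continuum of distinct solutions with the same datum.*
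2. *This solution is a limit of weak solutions whose data are bounded, compactly supported, and converge to $\bar\rho$ in every $L^p$, $p<\infty$. In case (B) the data also converge in $L^\infty$.*

Dilating $x$ and $y$ together normalizes $|\Omega|=1$. Case (A) answers the uniqueness question in the Benamou–Brenier class for every finite $p$. Case (B) contrasts with Yudovich's uniqueness theorem for planar Euler vorticities in $L^1\cap L^\infty$.

The usual conservation laws do not select among these solutions. The velocity is orthogonal to $y-\nabla\psi_t$, so the energy $W_2^2(\rho_t,1_\Omega)$ is constant [AGS, §8.4]. The velocity is also divergence free and locally $BV$, so each $\rho_t$ is a rearrangement of $\bar\rho$ [A]. We will not use these two facts.

The theorem does not cover data that are both bounded and compactly supported, data bounded below, or the planar problem.

### The mechanism

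The domain is a channel whose horizontal slices become very elongated near the bottom. A layer of fluid in such a slice stays in place only if its dual density is concentrated enough. Otherwise a virial identity drives it away from the middle of the channel. Holding all layers in place, down to the bottom, requires

$$\int\sup_{y_1,y_2}\rho\;dy_3=\infty.$$

Our stationary solution satisfies this, but its truncations do not. We show that every truncated column collapses from the bottom, and that the collapse reaches a fixed scale in a time independent of the truncation.

Recent preprints [Ch, Co, HQSZ] obtain unforced non-uniqueness for planar Euler with unbounded vorticity. Passing to the limit in perturbations of a multiscale steady state is also the outer strategy of [Co]. Our argument uses no linear instability. Virial identities, point selection, and taking the density to be a function of the stream function are classical devices.

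## 2. Setting

Write $x=(x',x_3)$ and $y=(y',z)$. Take $\lambda=-1$ in case (A) and $\lambda=3$ in case (B). For real $\kappa\ge0$ set

$$h_\kappa=e^{-\kappa},\quad \sigma_\kappa=e^{\kappa^{2/3}},\quad w_\kappa=\frac{\sqrt{h_\kappa}}{\sigma_\kappa},\quad \ell_\kappa=\sigma_\kappa^\lambda,\quad S_\kappa=\frac{\ell_\kappa h_\kappa}{w_\kappa^2}=\sigma_\kappa^{\lambda+2}.$$

We use the following facts, as $k\to\infty$, without comment.

- $k=S_k^{o(1)}$ and $S_k=h_k^{-o(1)}$.
- Shifting the index $k$ by $O(1)$ changes each of the five quantities by a bounded factor. Shifting it by $O(\sqrt k)$ changes them by a factor $S_k^{o(1)}$.
- $\sigma_{k-\sqrt k}/\sigma_k$ decays faster than any power of $k$.

Define $W$ by $W(h_\kappa)=w_\kappa$. With $\alpha=\frac12+\frac23\kappa^{-1/3}$ we have $hW'=\alpha W$ and $h^2W''=(\alpha^2-\alpha+\frac29\kappa^{-4/3})W$. So $W$ is increasing and concave near $0$. For a large integer $k_0$, the set

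$$\Omega=\{|x_1|<1,\ \ 0<x_3<h_{k_0},\ \ |x_2|<W(x_3)\}$$

is therefore convex. Its volume below height $h_\kappa$ is

$$V_\kappa=4\int_\kappa^\infty h_\mu w_\mu\,d\mu\asymp h_\kappa w_\kappa=\sigma_\kappa^2w_\kappa^3 .$$

Constants $c,C>0$ never depend on $k_0$, on the scale, or on the solution. We take $k_0$ so large that the asymptotic inequalities involving only such constants hold at all indices $\ge k_0$, for both values of $\lambda$.

Put $Z(\kappa)=-\int_{k_0}^\kappa\ell_\mu\,d\mu$, a decreasing function. We say that $y$ has *level* $\kappa$ if $z=Z(\kappa)$. Define functions of $z$ by

$$m(Z(\kappa))=4h_\kappa w_\kappa/\ell_\kappa,\qquad \Lambda(Z(\kappa))=\sigma_\kappa^2/\ell_\kappa\qquad(\kappa>k_0),$$

and set both to zero elsewhere. Then $m\,dz$ gives mass $V_\kappa$ to the levels $>\kappa$, and it has finite moments of all orders. In case (A) its support is compact. In case (B), $\Lambda\le1$ and $\Lambda\to0$ as $z\to-\infty$.

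### Potentials

Let $\mathcal M_R$ be the set of measures of mass $|\Omega|$ that are even in $y'$, are concentrated on $\{|y'|\le R\}$, and have $z$-marginal at most $2m\,dz$. This set is weakly compact. On it, $\nabla\phi$ is bounded in every $L^p(\Omega)$, $p<\infty$. Morrey's inequality gives

$$|\phi(x)-\phi(\tilde x)|\le C_*|x-\tilde x|^{0.99},\qquad C_*=C_*(\Omega,R).\tag{1}$$

Normalize $\int_\Omega\phi=0$. By Arzelà–Ascoli and uniqueness of $\phi$, weak convergence in $\mathcal M_R$ implies uniform convergence of $\phi$, and hence of $\psi$. By uniqueness, both are even in the horizontal variables. Set

$$g(h)=\phi(0,0,h),\qquad f(x)=\phi(x)-g(x_3).$$

Evenness and convexity give

$$0\le f(x)\le x'\cdot y'\qquad\text{for }y\in\partial\phi(x).\tag{2}$$

### Solutions

Let $A$ be the absolute constant of Proposition 3 below. A density of mass $|\Omega|$ is *admissible* if it is even in $y'$ and

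$$\rho\le2A\Lambda(z),\qquad\int\rho\,dy'\le2m(z).\tag{3}$$

Admissible densities are bounded in every $L^p$, $p<\infty$, because $\int\Lambda^{p-1}m\,dz<\infty$. An *admissible solution* is a global weak solution for which each $\rho_t$ is admissible and concentrated on $\{|y'|\le\frac1{100}+2t\}$. Such a solution stays in class (A), respectively (B).

**Lemma 2.** *Every admissible density concentrated on $\{|y'|\le\frac1{100}\}$ is the datum of an admissible solution. Every sequence of admissible solutions has a subsequence that converges weakly, locally uniformly in time, to an admissible solution.*

*Proof.* Admissible solutions are equi-Lipschitz in $W_1$ on bounded time intervals, so a subsequence converges. For each $t$ the densities converge weakly in $L^2$. The convex functions $\psi_t$ converge uniformly, so their bounded gradients converge in $L^2_{\rm loc}$. Hence the limit solves (SG).

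For existence we use a time-stepping scheme, following [BB]. On $[i\varepsilon,(i+1)\varepsilon]$, transport the density along $J(y-\nabla\psi_{i\varepsilon}*\chi_\varepsilon)$, where $\chi_\varepsilon$ is a radial mollifier. This flow preserves each horizontal plane and its area measure. It commutes with $y'\mapsto-y'$ and satisfies $\frac d{dt}|y'|\le2$. All the constraints are therefore preserved, and the same compactness argument applies as $\varepsilon\to0$. ∎

## 3. The stationary solution

**Proposition 3.** *There is a stationary weak solution $\bar\rho\in\mathcal M_{1/100}$ with $z$-marginal $m$ and $\bar\rho\le A\Lambda(z)$, where $A$ is an absolute constant. Its potential satisfies $\bar f\le Cw_k^2$ on $\Omega\cap\{h_{k+1}<x_3<h_k\}$ for every $k\ge k_0$.*

*Proof.* Let $\delta$ be a small absolute constant. In this proof $c$ and $C$ do not depend on $\delta$. For $z=Z(\kappa)$ we drop the index $\kappa$ and put

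$$B_z=\{|y_1|\le\delta w^2,\ |y_2|\le\delta w\},\qquad\eta=\delta^2w^2,\qquad\epsilon=\delta^{1/3}S^{-1/2}.$$

Let $\mathcal K$ be the set of measures that are even in $y'$, have $z$-marginal $m\,dz$, and are concentrated on $\{y'\in B_z\}$. It is nonempty, convex and weakly compact.

**Step 1: levels determine heights.** Let $\rho\in\mathcal K$, let $y$ have level $\kappa$ with $y'\in B_z$, and let $x\in\partial\psi(y)$. We claim that

$$h_{\kappa+3\epsilon}<x_3<h_{\kappa-3\epsilon}.\tag{4}$$

Suppose $x_3\le h_{\kappa+3\epsilon}$. Since $V_{\kappa+\epsilon}>V_{\kappa+2\epsilon}$, there is a point $\tilde x$ with $\tilde x_3\ge h_{\kappa+2\epsilon}$ such that $\tilde y=\nabla\phi(\tilde x)$ has level $>\kappa+\epsilon$ and $\tilde y'\in B_{\tilde z}\subset B_z$. Monotonicity of $\partial\psi$ and concavity of $W$ give

$$c\epsilon^2\ell\,\tilde x_3\le(z-\tilde z)(\tilde x_3-x_3)\le(x'-\tilde x')\cdot(y'-\tilde y')\le4\delta w^2+4\delta wW(\tilde x_3)\le C\delta w^2\tilde x_3/h.$$

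Thus $\delta^{2/3}=\epsilon^2S\le C\delta$, which is false for small $\delta$.

Suppose instead $x_3\ge h_{\kappa-3\epsilon}$. By volume, some $\tilde x$ with $\tilde x_3<h_{\kappa-2\epsilon}$ is sent to a level $\tilde\kappa<\kappa-\epsilon$. The lower bound just proved gives $\tilde\kappa>\kappa-5$. The same computation, with the two points exchanged, gives a contradiction. This proves (4).

**Step 2: a fixed point.** Define the stream function

$$\Psi(y)=\psi(y',z)-\psi(0,z)-\tfrac12|y'|^2.$$

By evenness and (4), $-\eta\le\Psi\le|y_1|+Cw|y_2|$ on $B_z$. Hence $\int_{B_z}(\eta-\Psi)_+\,dy'\ge c\eta^3/w$. Set

$$\mathcal T\rho=m(z)\,\frac{(\eta-\Psi)_+1_{B_z}}{\int_{B_z}(\eta-\Psi)_+\,dy'}.$$

Then $\mathcal T\rho\le Cmw/\eta^2\le A\Lambda$ with $A=C\delta^{-4}$. The map $\mathcal T:\mathcal K\to\mathcal K$ is continuous because $\psi$ depends continuously on $\rho$. The Schauder–Tychonoff theorem gives a fixed point $\bar\rho$. The bound on $\bar f$ follows from (2) and (4).

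From now on the potentials are those of $\bar\rho$. Write $\nabla'$ for the horizontal gradient. Integrating by parts, and dropping a nonpositive boundary term,

$$\int_{B_z}(y'\cdot\nabla'\Psi)(\eta-\Psi)_+\,dy'\le\int_{B_z}(\eta-\Psi)_+^2\,dy'\le2\eta\int_{B_z}(\eta-\Psi)_+\,dy'.$$

Since $|y'|^2\le2\eta$ on $B_z$, we obtain

$$\int(y'\cdot\nabla'\psi)\,\bar\rho\,dy'\le4\eta\,m(z).\tag{5}$$

**Step 3: the support avoids $\partial B_z$.** Fix $z=Z(\kappa)$. By symmetry $\partial\psi(0,z)$ contains a point $(0,0,b)$, so $\psi(0,z)=bz-g(b)$. Let

$$Q=(-1,1)\times(-w/2,w/2),\qquad U=Q\times\big((1-\delta^{2/3}\epsilon)b,\,b\big).$$

By (4), $U\subset\Omega$, and $\nabla\phi$ sends almost every point of $U$ to a level within $C\epsilon$ of $\kappa$. These levels have total mass at most $C\epsilon hw$. So (2) and (5) give $\int_Uf\le C\eta\,\epsilon hw$. The mean of $f$ on $U$ is therefore at most $C\delta^{4/3}w^2$.

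Also $|\partial_3\phi-z|\le C\epsilon\ell$ almost everywhere in $U$. By continuity, $\phi-zx_3$ is $C\epsilon\ell$-Lipschitz on every vertical segment of $U$, including the axis. The vertical oscillation of $f$ in $U$ is thus at most $C\delta^{2/3}\epsilon^2\ell h=C\delta^{4/3}w^2$. It follows that the mean of $f(\cdot,b)$ on $Q$ is at most $C\delta^{4/3}w^2$.

For $\xi\in Q$, the definition of $\psi$ and evenness give

$$\psi(y',z)-\psi(0,z)\ge|\xi\cdot y'|-f(\xi,b).$$

Average over $\xi\in Q$. For $y'\in\partial B_z$ and $\delta$ small,

$$\Psi\ge\big(\tfrac14\delta-C\delta^{4/3}-\delta^2\big)w^2>\eta.$$

Thus $(\eta-\Psi)_+1_{B_z}$ is Lipschitz on each horizontal plane. On that plane the flux $\bar\rho\,J(y-\nabla\psi)=-\bar\rho\,J\nabla\Psi$ is a constant multiple of the rotated gradient of $(\eta-\Psi)_+^21_{B_z}$. It is therefore divergence free. ∎

## 4. Flat scales

In this section $\rho$ is any admissible density concentrated on $\{|y'|\le1/8\}$. We write

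$$y=(q,-v,z),\qquad r=\max(|q|^{1/2},|v|),\qquad\theta=qv .$$

Note that $|\theta|\le r^3$. With $x=\nabla\psi(y)$, the characteristics of (SG) are

$$\dot q=v+x_2,\qquad\dot v=x_1-q,\qquad\dot z=0.\tag{6}$$

They satisfy the virial identity $\dot\theta=D$, where

$$D=N+v^2+2x_2v-q^2,\qquad N=x'\cdot y'=x_1q-x_2v\ge0.\tag{7}$$

For integers $k\ge k_0$ set

$$F_k=k^{20}w_k^2,\qquad R_k=\{|x_1|\le\tfrac12+\tfrac1k,\ |x_2|\le\tfrac14w_k\},\qquad\zeta_k=g'(h_k-).$$

The sequence $\zeta_k$ is nonincreasing, and $F_k/h_k=\ell_kS_k^{-1+o(1)}$. Since $w_{k+1}/w_k\to e^{-1/2}$, we have $R_k\times(h_{k+2},h_k)\subset\Omega$.

**Definition.** A height $h\in(h_{k+1},h_k)$ is *good* if $f(\cdot,h)\le F_k$ on $R_k$. The density is *flat at scale $k$* if the heights in this interval that are not good have measure at most $h_k/100$. It is *flat down to $j$* if it is flat at all scales $k_0\le k\le j$.

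The first lemma says that the fluid at a flat scale must be spread over a definite range of levels.

**Lemma 4.** *Suppose $\rho$ is flat at scale $k$.*

*(i) On a set $E\subset\Omega$ with $|E|\ge cV_k$, the point $y=\nabla\phi(x)$ satisfies*

$$|q|\le CF_k,\qquad|v|\le CF_k/w_k,\qquad\zeta_{k+1}-CF_k/h_k\le z\le\zeta_k+CF_k/h_k.$$

*(ii) The levels $\ge k-\sqrt k$ carry positive mass, and*

$$\zeta_k-\zeta_{k+1}\ge\ell_kS_k^{-1/20},\qquad\zeta_k\ge Z(k+2\sqrt k),\qquad\zeta_{k+1}\le Z(k-2\sqrt k).\tag{8}$$

*Proof.* (i) Let $E$ consist of the points of differentiability with $x'\in\frac12R_k$ and with $x_3\in[0.5h_k,0.8h_k]$ good. The bounds on $q$ and $v$ follow from convexity, since $0\le f\le F_k$ on the slice. Choose a good height $b\in(0.9h_k,h_k)$. Then

$$z(b-x_3)\le\phi(x',b)-\phi(x)\le F_k+\zeta_k(b-x_3).$$

A good height in $(h_{k+1},0.4h_k)$ gives the lower bound on $z$ in the same way.

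(ii) Let $I$ be the interval of levels allowed by (i). The bounds on $q$ and $v$ describe a rectangle of area $Ck^{40}w_k^3$. By (3), the part of $E$ sent to a set $I'$ of levels has volume at most

$$Ck^{40}w_k^3\int_{I'}\sigma_\kappa^2\,d\kappa.$$

For $I'=(k_0,k-\sqrt k)$ this is $o(V_k)$. The levels $>k+\sqrt k$ also have mass $o(V_k)$, by the marginal bound in (3). So at least half of $E$ is sent to the interval $I\cap[k-\sqrt k,k+\sqrt k]$.

Since $V_k\asymp\sigma_k^2w_k^3$, this interval has length at least $S_k^{-o(1)}$. Its image under $Z$ has length at least $\ell_kS_k^{-o(1)}$. As $F_k/h_k=\ell_kS_k^{-1+o(1)}$, all three inequalities in (8) follow. ∎

The next lemma bounds the virial from below for particles with $z\le\zeta_j$. From here on, "large" may depend on $\Omega$ through (1).

**Lemma 5.** *Let $j$ be large and let $\rho$ be flat down to $j$. Let $x\in\Omega$ and $y\in\partial\phi(x)$, with $|y'|\le1/8$ and $z\le\zeta_j$. Put*

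$$d=\min\{h_j^{0.9},\ F_{j-1}+(\zeta_{j-1}-z)h_{j-1}\}.$$

*Then:*

*(a) $|x_2|\le r+Cw_j$. If $x_3>h_{j-2}$, then $2r^2\ge S_j^{0.9}w_j^2$.*

*(b) $D\ge-Cw_j^2$ and $D\ge\frac18r^2-d-Cw_j^2$.*

*(c) If $0<\varepsilon\le1$ and either $x_3>h_{j-2}$ or $|x_1|\ge\varepsilon$, then $D\ge\frac\varepsilon8r^2-Cw_j^2$.*

*Proof.* Choose a good height $b\in(h_j,h_{j-1})$. The subgradient inequality, tested at $(\pm\frac12,0,b)$, gives

$$N\ge\tfrac12|q|-F_{j-1}+\int_b^{x_3}(g'(h)-z)\,dh.\tag{9}$$

The integrand is nonnegative for $h\ge b$.

Call $x$ *high* if $x_3>h_{j-2}$. In that case $x_3\in(h_{i+1},h_i]$ for some $i$ with $k_0\le i\le j-3$. On $(h_{i+2},h_{i+1})\subset(b,x_3)$ we have $g'-z\ge\zeta_{i+2}-\zeta_{i+3}$. By (8), the integral in (9) is at least $cS_i^{0.95}w_i^2$. This quantity decreases in $i$, and $|x_2|\le w_i$. Hence

$$N\ge\tfrac12|q|+8x_2^2+S_j^{0.9}w_j^2\qquad\text{if $x$ is high.}\tag{10}$$

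Since $N\le r^2+|x_2|r$, we get $|x_2|\le r$ and $N\le2r^2$ for high $x$. If $x$ is not high, then $|x_2|\le Cw_j$. This proves (a).

Next we show that in all cases

$$N\ge\tfrac12|q|-d.\tag{11}$$

If $x_3\ge b$, this follows from (9), because $F_{j-1}\le d$. If $x_3<b$, the integral in (9) is at least $-(\zeta_{j-1}-z)h_{j-1}$. In that case we may also test the subgradient inequality at $(\pm\frac12,0,x_3)$, which gives $N\ge\frac12|q|-f(\frac12,0,x_3)$. By (1),

$$f(\tfrac12,0,x_3)\le F_{j-1}+2C_*h_{j-1}^{0.99}\le h_j^{0.9}.$$

This proves (11).

If $|q|\ge4h_j^{0.9}$, then $N\ge|q|/4\ge2q^2$. Otherwise $q^2\le w_j^2$. So $q^2\le\frac12N+w_j^2$. By (10), $2x_2^2\le\frac14N+Cw_j^2$. Using $2x_2v\ge-\frac12v^2-2x_2^2$ in (7), we find

$$D\ge\tfrac14N+\tfrac12v^2-Cw_j^2.$$

With $N\ge0$ and (11), this proves (b). With (10), it proves (c) for high $x$. If $x$ is not high and $|x_1|\ge\varepsilon$, use $N\ge\varepsilon|q|-Cw_j|v|$ and Young's inequality. ∎

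At the first scale that is not flat, a definite amount of fluid has $r$ much larger than the width of the channel.

**Lemma 6.** *Let $k$ be large. Suppose $\rho$ is flat down to $k-1$ but not flat at scale $k$. Then on a set $E\subset\Omega$ with $|E|\ge ck^{-2}V_k$, the point $y=\nabla\phi(x)$ satisfies*

$$r\ge\tfrac12k^{10}w_k,\qquad|\theta|\le h_k^{1.4},\qquad Z(k+\sqrt k)\le z\le\zeta_{k-2}\le Z(k-3\sqrt k).$$

*Proof.* Let $P=\{|x_1|\le\frac12k^{-2},\ |x_2|\le\frac1{16}w_k\}$. Then $R_k+2P\subset R_{k-1}$.

If $h\in(h_{k+1},h_k)$ is not good, then $f(\xi,h)>F_k$ for some $\xi\in R_k$. By convexity, $f(\cdot,h)>F_k$ on at least half of $\xi+P$. Thus

$$E_0=\{x'\in R_k+P,\ \ h_{k+1}<x_3<h_k,\ \ f>F_k\}$$

has volume at least $ck^{-2}V_k$. On $E_0$ we have $F_k<N\le r^2+w_kr$, which gives the bound on $r$.

Choose a good height $b\in(2h_k,h_{k-1})$. By (1), $0\le f\le h_k^{0.98}$ on $R_{k-1}\times(h_{k+1},h_k)$. Convexity gives $|q|\le Ck^2h_k^{0.98}$ and $|v|\le Ch_k^{0.98}/w_k$ on $E_0$. So $|\theta|\le h_k^{1.46-o(1)}\le h_k^{1.4}$.

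Comparing with the point $(x',b)$ as in Lemma 4 gives $z\le\zeta_{k-1}+F_{k-1}/h_k$. By (8), this is at most $\zeta_{k-2}$, and $\zeta_{k-2}\le Z(k-3\sqrt k)$. Finally, remove from $E_0$ the points sent to levels $>k+\sqrt k$. Their volume is $o(k^{-2}V_k)$. ∎

## 5. Truncated solutions collapse

Call an admissible solution *truncated* if it vanishes at all levels $>n$ for some finite $n$. The $z$-marginal is conserved, so this is a property of the datum.

**Proposition 7.** *There is $T_0>0$ such that for every $T\in(0,T_0]$ there is an integer $k_1$ with the following property. No truncated admissible solution is flat down to $k_1$ at every time in $[0,T]$.*

The essential point is that $k_1$ does not depend on $n$.

Take $T_0\le1/20$, so that $|y'|\le1/8$ and Section 4 applies at each time. Below, $T_0$ is chosen small and then $k_1$ large. Suppose that a truncated solution is flat down to $k_1$ throughout $[0,T]$. Let $K(t)>k_1$ be the first scale at which $\rho_t$ is not flat. It is finite by Lemma 4(ii). This is the only use of the truncation.

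### Principal times

Put $\tau_k=h_k^{1/4}$. Call $t\in[0,T]$ *principal* if $|s-t|>\tau_{K(s)}$ for every $s\in[0,T]$ with $K(s)<K(t)$. For a principal time $t$,

$$\rho_s\text{ is flat down to }j\quad\text{whenever }j<K(t),\ s\in[0,T],\ |s-t|\le\tau_j.\tag{12}$$

If $t$ is not principal, we can move to a time $s$ with $K(s)<K(t)$ and $|s-t|\le\tau_{K(s)}$. This process terminates, and $\sum_{j\ge k}\tau_j\le5\tau_k$. Therefore

$$\text{every }t\in[0,T]\text{ lies within }5\tau_{K(t^*)}\text{ of some principal time }t^*.\tag{13}$$

### Trajectories

The velocity is bounded on the support of the solution. The superposition principle [AGS, Theorem 8.2.1] therefore gives a measure $\Pi$ of mass $|\Omega|$ on absolutely continuous curves $y(\cdot)$ with two properties. Almost every curve solves (6), with $x(s)=\nabla\psi_s(y(s))$. For every $s$, the law of $y(s)$ is $\rho_s$.

Consequently, for every $s$, the law of $x(s)$ is Lebesgue measure on $\Omega$, and $y(s)=\nabla\phi_s(x(s))$ for almost every curve.

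Suppose Lemma 5 applies with index $j$ along a trajectory on some time interval. Then $|\dot v|\le2$ and $|\dot q|\le2r+Cw_j$ there. Hence

$$\max(r,w_j)\text{ is $C$-Lipschitz in time on that interval.}\tag{14}$$

We now show that at each principal time a definite mass escapes and does not return, either forward or backward in time.

**Lemma 8.** *Let $t\in[T/4,3T/4]$ be principal, and let $k=K(t)$. There is a set $\Gamma_t$ of trajectories with $\Pi(\Gamma_t)\ge ck^{-2}V_k$ such that each of them has level $\ge k-3\sqrt k$, satisfies $|\theta(t)|\le h_k^{1.4}$, and satisfies*

$$\theta\ge h_k^{1.3}\ \text{ on }[t+\tau_k,T]\qquad\text{or}\qquad\theta\le-h_k^{1.3}\ \text{ on }[0,t-\tau_k].$$

*Proof.* Write $w=w_k$ and $S=S_k$, and put

$$k'=\lfloor k-6\sqrt k\rfloor,\qquad a=k^9w,\qquad b_*=S^{2/5}w.$$

Since $k>k_1$ is large, $2a\le b_*\le\tau_k\le T/4$. By (12), $\rho_s$ is flat down to $k-1$ for $|s-t|\le\tau_k$. By (8),

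$$Z(k-3\sqrt k)\le\zeta_j(s)\quad\text{whenever $j\le k'$ and $\rho_s$ is flat down to $j$.}\tag{15}$$

**Step 1: the stratification persists for time $b_*$.** We claim that, for an absolute integer $M$,

$$\zeta_{k-2}(t)\le\zeta_{k-M}(s)\qquad\text{for }|s-t|\le b_*.\tag{16}$$

Apply Lemma 4(i) at time $s$ and scale $k-M+1$. This gives a set of trajectories of mass at least $cV_{k-M+1}$. Fix $M\ge5$ so that this exceeds $V_{k-4}$. From now on constants may depend on $M$. By Lemma 4, these trajectories satisfy

$$r(s)\le Ck^{20}w,\qquad z\le\zeta_{k-M}(s)\le Z(k-3\sqrt k).$$

By (15), we may use (14) with $j=k'$ between times $s$ and $t$. Since $w_{k'}=S^{o(1)}w$, we get $r(t)\le Cb_*$.

Because their mass exceeds $V_{k-4}$, a positive mass of these trajectories has $x_3(t)>h_{k-4}$. If one of those had $z\le\zeta_{k-2}(t)$, Lemma 5(a) with $j=k-2$ would give

$$cS^{0.9}w^2\le r(t)^2\le CS^{0.8}w^2,$$

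which is impossible. So $\zeta_{k-2}(t)<z\le\zeta_{k-M}(s)$, proving (16).

**Step 2: acceleration.** Consider the trajectories for which $x(t)$ lies in the set $E$ of Lemma 6. By (16), Lemma 5 applies to them with $j=k-M$ for $|s-t|\le b_*$. Thus $\dot\theta\ge-Cw^2$, and

$$\dot\theta\ge\tfrac18k^{-4}r^2-Cw^2\quad\text{unless}\quad x(s)\in G:=\Omega\cap\{x_3\le h_{k-M-2},\ |x_1|<k^{-4}\}.\tag{17}$$

Consider the interval $[t-a,t+a]$, together with the intervals $t\pm[b,2b]$ for $b=2^ia$, $i\ge0$, $2b\le b_*$. There are at most $k$ of them. The law of $x(s)$ is Lebesgue measure. So, by Fubini and Markov, the trajectories that spend more than half of one of these intervals in $G$ have mass at most

$$2k|G|\le Ck^{-3}V_k.$$

Discard them, and let $\Gamma_t$ be the remaining set. Then $\Pi(\Gamma_t)\ge ck^{-2}V_k$. The assertions on the level and on $\theta(t)$ follow from Lemma 6.

Fix a trajectory in $\Gamma_t$. By (14) and $r(t)\ge\frac12k^{10}w$, we have $r\ge a$ on $[t-a,t+a]$. So (17) gives

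$$\theta(t+a)-\theta(t-a)\ge(\tfrac18k^{-4}-Ck^{-18})a^3\ge2k^{-15}a^3.$$

Hence $\theta(t+a)\ge k^{-15}a^3$ or $\theta(t-a)\le-k^{-15}a^3$. We treat the first case. In the second, the same argument applies to $s\mapsto-\theta(2t-s)$.

Suppose $\theta(t+b)\ge k^{-15}b^3$, where $b=2^ia$ and $2b\le b_*$. On $[t+b,t+2b]$ we have $\theta\ge(k^{-15}-Ck^{-18})b^3$, and so $r\ge\theta^{1/3}\ge\frac12k^{-5}b$. By (17),

$$\theta(t+2b)\ge(\tfrac1{64}k^{-14}-Ck^{-18})b^3\ge k^{-15}(2b)^3.$$

By induction there is a time $t_1\in[t,t+b_*]$ with

$$\theta(t_1)\ge k^{-15}(b_*/2)^3\ge2S^{1.1}w^3.$$

**Step 3: up to time $t+\tau_k$.** On $[t_1,t+\tau_k]$ apply Lemma 5 with $j=k'$, as (15) allows. We have $z\ge Z(k+\sqrt k)$, and $\zeta_{k'-1}(s)\le Z(k-9\sqrt k)$ by (8). Hence $d\le S^{1+o(1)}w^2$.

If $\theta\ge S^{1.1}w^3$, then $|q|\ge S^{1.05}w^2$ or $|v|\ge S^{0.05}w$. In the first case Lemma 5(b) gives $\dot\theta\ge w^2$. In the second case the same follows from the inequality $D\ge\frac12v^2-Cw_{k'}^2$, shown in the proof of Lemma 5. So $\theta$ increases on the whole interval, and

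$$\theta(t+\tau_k)\ge w^2(\tau_k-b_*)=h_k^{1.25+o(1)}\ge2h_k^{1.3}.$$

**Step 4: up to time $T$.** Suppose $i\le k$, $t+\tau_i\le T$ and $\theta(t+\tau_i)\ge2h_i^{1.3}$. Since $\tau_i\le T_0$, the index $i$ is large if $T_0$ is small.

By (12) and (15), Lemma 5 applies on $[t+\tau_i,\min(t+\tau_{i-1},T)]$ with $j=\min(i-1,k')$. Here $i-7\sqrt i\le j\le i$, so $h_j=h_i^{1+o(1)}$. Whenever $\theta\ge h_i^{1.3}$, Lemma 5(b) gives

$$\dot\theta\ge\tfrac18\theta^{2/3}-Ch_j^{0.9}\ge h_i^{0.9}.$$

So $\theta$ increases on this interval. If $t+\tau_{i-1}\le T$, then $\theta(t+\tau_{i-1})\ge ch_i^{1.15}\ge2h_{i-1}^{1.3}$. Downward induction from $i=k$ shows that $\theta$ increases on $[t+\tau_k,T]$. ∎

*Proof of Proposition 7.* For each $k>k_1$, choose a maximal family of principal times in $[T/4,3T/4]$ that have $K=k$ and mutual distances at least $\tau_k$. Let $n_k$ be its cardinality.

A trajectory belongs to at most two of the corresponding sets $\Gamma_t$. Indeed, suppose it belonged to three, at times $t'<t''<t'''$. Lemma 8 at $t''$ would give $|\theta|\ge h_k^{1.3}$ at $t'$ or at $t'''$. But $|\theta|\le h_k^{1.4}$ at both of these times.

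All these trajectories have level $\ge k-3\sqrt k$. By (3),

$$n_k\cdot ck^{-2}V_k\le4V_{k-3\sqrt k},\qquad\text{so}\qquad n_k\le e^{C\sqrt k}.$$

Choose $k_1$ with $5\tau_{k_1}<T/12$. By (13) and maximality, $[T/3,2T/3]$ is covered by the intervals of radius $6\tau_k$ around the chosen times. Therefore

$$\frac T3\le12\sum_{k>k_1}e^{C\sqrt k-k/4}.$$

This is false once $k_1$ is large in terms of $T$. ∎

## 6. Proof of Theorem 1

Let $\bar\rho$ be given by Proposition 3. It belongs to class (A) when $\lambda=-1$ and to class (B) when $\lambda=3$. Set

$$\rho_0^n=c_n\,\bar\rho\,1_{\{z>Z(n)\}},\qquad c_n=\frac{|\Omega|}{|\Omega|-V_n}\to1.$$

For large $n$ these densities are admissible, bounded and compactly supported. They converge to $\bar\rho$ in every $L^p$, $p<\infty$. In case (B) they also converge in $L^\infty$, because $\Lambda(z)\to0$ as $z\to-\infty$.

Lemma 2 gives truncated admissible solutions $\rho^n$ with these data. A subsequence converges to an admissible solution $\rho$ with $\rho_0=\bar\rho$.

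Suppose $\rho_t=\bar\rho$ on some interval $[0,T]$. We may assume $T\le T_0$. Let $k_1$ be given by Proposition 7. The potential depends uniformly continuously on the measure in the compact set $\mathcal M_{1/8}$. So, along the subsequence,

$$\sup_{0\le t\le T}\|\phi_t^n-\bar\phi\|_{L^\infty(\Omega)}\to0.$$

By Proposition 3, $\bar f\le F_k/2$ at every scale $k$. Hence, for large $n$, $\rho_t^n$ is flat down to $k_1$ for all $t\in[0,T]$. This contradicts Proposition 7.

So $\rho$ is not constant on any interval $[0,T]$. Each delayed curve $\rho_{(t-\tau)_+}$ is a weak solution with datum $\bar\rho$. These curves are distinct, since $\tau$ is the infimum of the times at which the curve differs from $\bar\rho$. ∎
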